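\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\matF}{\mathbb{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Prob}{Prob}

\title{Hyperbolic manifolds with linear waist \\ in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed arithmetic hyperbolic $n$-manifold of simplest type, and every closed hyperbolic $3$-manifold, has a tower of finite covers that are higher-dimensional topological expanders: for every $k\leq n-1$, each continuous map from one of the covers to $\mathbb R^k$ has a fibre whose $(n-k)$-dimensional measure is at least a fixed multiple of the volume of the cover.

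When $k\leq n-2$ there is also a version that does not involve the metric of the fibres: however the cover is triangulated, the number of simplices meeting some fibre is at least a fixed multiple of the volume.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M_1,M_2,\ldots$ be finite covers of a closed Riemannian $n$-manifold, with volumes tending to infinity. We say that they have \emph{linear waist in codimension $k$} if there is $c>0$ such that every continuous map $f\colon M_i\to\matR^k$ has a fibre with
$$\calH^{n-k}\big(f^{-1}(y)\big)\geq c\vol(M_i),$$
where $\calH^{m}$ is the $m$-dimensional Hausdorff measure. No faster growth is possible, as one sees by lifting a generic piecewise linear map from the base.

For $k=1$ this is the Riemannian form of a family of expander graphs. The problem of finding such families for $k\geq 2$, with hyperbolic manifolds as a basic test case, goes back to Gromov \cite{G1,G2}; see also \cite{GG,Gu}. Its combinatorial counterpart has been solved in \cite{EK,DKW}, following \cite{KKL} for $k=2$:

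\begin{thm}[Evra -- Kaufman, Dotterrer -- Kaufman -- Wagner] \label{EK:thm}
For every $k$ there are arbitrarily large finite $k$-complexes of bounded degree, such that every continuous map from one of them to $\matR^k$ has a fibre meeting a definite proportion of the $k$-simplices.
\end{thm}

Less is known for manifolds. Linear waist inequalities in codimension $2$, for suitably regular maps, were proved by Bader and Sauer \cite{BS} when the fundamental group has Kazhdan's property (T), and by Fr\k{a}czyk and Lowe \cite{FL} for octonionic hyperbolic manifolds. Real hyperbolic lattices never have property (T), and to our knowledge no family of real hyperbolic manifolds was known to have linear waist in any codimension $k\geq 2$, even for maps from $3$-manifolds to the plane. We construct such families in all dimensions and for all $k\leq n-1$.

\begin{thm} \label{main:thm}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and of dimension $n\geq 3$, or any closed hyperbolic manifold of dimension $n=3$. There are $c>0$ and a tower of connected finite covers $M_i\to M$ with $\vol(M_i)\to\infty$, such that the following hold for every continuous map $f\colon M_i\to\matR^k$:
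\begin{enumerate}
\item if $1\leq k\leq n-1$, some fibre of $f$ has $\calH^{n-k}$-measure at least $c\vol(M_i)$;
\item if $1\leq k\leq n-2$, then for every triangulation of $M_i$ some fibre of $f$ meets at least $c\vol(M_i)$ of the $n$-simplices.
\end{enumerate}
\end{thm}

In (2) nothing is assumed about the size, the shape or the degree of the triangulation. We also obtain:

\begin{cor} \label{main:cor}
For $M$ as in Theorem \ref{main:thm}:
\begin{enumerate}
\item the complexes of Theorem \ref{EK:thm} with $k=n-1$ can be taken to be the $(n-1)$-skeleta of triangulated finite covers of $M$;
\item for every positive function $\omega(t)\to\infty$, there is a tower of finite covers of $M$ with injectivity radius tending to infinity, for which Theorem \ref{main:thm} holds with $1/\omega(\vol(M_i))$ in place of $c$.
\end{enumerate}
\end{cor}

Our strategy is borrowed from Martelli and Reid \cite{MR}. To control the spectrum of the Dirac operator, they prescribe a spin structure on a geometrically finite piece of an arithmetic manifold, namely a cusp, and use the virtual retractions of Bergeron, Haglund and Wise \cite{BHW} to extend it over a finite cover. Here the piece is convex cocompact, and the structure is a cochain map to an expanding complex. This is done in \S \ref{covers}. In \S \ref{fibres} we show that such a map forces large fibres.

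\section{The construction of the covers} \label{covers}

\subsection{Preliminaries} \label{prelim}
Throughout this section $Y$ is a finite connected simplicial complex of dimension at most $n-1$, with fundamental group $\Lambda$ and universal cover $\tilde Y$. Signs that depend only on the degree are absorbed into chain maps without mention.

Let $N$ be a closed connected oriented triangulated $n$-manifold. A homomorphism $\pi_1(N)\to\Lambda$ determines a possibly disconnected cover $\tilde N\to N$ with a free action of $\Lambda$. Consider a $\Lambda$-equivariant cochain map
$$\Theta\colon C^*_c(\tilde N;\matQ)\longrightarrow C^*_c(\tilde Y;\matQ)$$
between the complexes of finitely supported simplicial cochains. The non-zero entries of its matrix form finitely many $\Lambda$-orbits, so there are boundedly many in each row and in each column. In particular $\Theta$ extends to all cochains. We say that $N$ \emph{carries} $Y$ if the homomorphism and $\Theta$ can be chosen so that $\Theta(1)=1$, where $1$ is the constant $0$-cochain.

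For instance, $N$ carries every subcomplex onto which it retracts, by restriction of cochains. An expanding $(n-1)$-complex need not embed in any $n$-manifold, even locally. Nevertheless:

\begin{thm} \label{carry:thm}
Every $M$ as in Theorem \ref{main:thm} has a finite cover that carries $Y$.
\end{thm}

\subsection{The doubling trick}
We first build a space that classifies the maps $\Theta$. Set $D_j=C_c^{n-j}(\tilde Y;\matQ)$. With the coboundary as differential, $D$ is a chain complex of free $\matQ\Lambda$-modules, concentrated in degrees $1\leq j\leq n$. Its complex of coinvariants is $D_\Lambda=C^{n-*}(Y;\matQ)$, so that $H_n(D_\Lambda)=H^0(Y;\matQ)=\matQ$.

Let $K$ be the simplicial $\matQ$-vector space associated to $D$ by the Dold -- Kan correspondence. It is connected, since $D_0=0$; this is where we use $\dim Y\leq n-1$. The group $\Lambda$ acts on $K$, and we let $E$ be the geometric realisation of the Borel construction $(E\Lambda\times K)/\Lambda$.

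Evaluating formal linear combinations gives a surjection $\matQ[K]\to K$, and hence an equivariant surjection
$$\pi\colon C_*(K;\matQ)\longrightarrow D$$
from the normalised chains of the simplicial set $K$. Composing with the projection $E\Lambda\times K\to K$ and taking coinvariants, we get a homomorphism
$$w\colon H_n(E;\matQ)\longrightarrow H_n(D_\Lambda)=\matQ.$$

\begin{lemma} \label{classify:lemma}
If there is a map $\varphi\colon N\to E$ with $w(\varphi_*[N])\neq 0$, then $N$ carries $Y$.
\end{lemma}

\begin{proof}
We may suppose that $\varphi$ is cellular. Let $\tilde N$ be the pull-back of the $\Lambda$-cover of $E$. Order the vertices of $N$, and consider the equivariant composition
$$C_c^j(\tilde N)\longrightarrow C_{n-j}(\tilde N)\longrightarrow C_{n-j}(K)\stackrel{\pi}{\longrightarrow} D_{n-j}=C_c^j(\tilde Y).$$
The first map is the cap product with the locally finite fundamental cycle, and the second is induced by $\varphi$. This is a cochain map. On invariant cochains, which we identify with coinvariants of finitely supported ones, it sends $1$ first to the fundamental cycle of $N$ and then to the constant $w(\varphi_*[N])$. We divide by this number.
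\end{proof}

\begin{lemma} \label{double:lemma}
The homomorphism $w$ is not zero.
\end{lemma}

\begin{proof}
For a complex $P$ of $\matQ\Lambda$-modules, write $H_*(\Lambda;P)$ for the homology of $C_*(E\Lambda)\otimes_\Lambda P$. We have $H_*(E;\matQ)=H_*(\Lambda;C_*(K;\matQ))$, and $H_*(\Lambda;D)=H_*(D_\Lambda)$ because $D$ is bounded and free. With $J=\ker\pi$ we get an exact sequence
$$H_n(E;\matQ)\stackrel{w}{\longrightarrow}H_n(\Lambda;D)\stackrel{\partial}{\longrightarrow}H_{n-1}(\Lambda;J).$$
We show that $\partial=0$.

Let $d\colon K\to K$ be multiplication by $2$. It commutes with $\Lambda$, and $\pi d_*=2\pi$. Since $K$ is a connected simplicial abelian group, its Pontryagin ring $H_*(K;\matQ)$ is the free graded-commutative algebra on $\pi_*(K)=H_*(D)$, embedded by the Hurewicz map \cite[Appendix]{MM}. So $d_*$ acts as $2^r$ on the span $S^r$ of the $r$-fold products of generators.

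In homology $\pi$ is a left inverse of the Hurewicz map. It is therefore an isomorphism on $S^1$, while it vanishes on the other $S^r$ because $\pi d_*=2\pi$. It follows that $H_*(J)=\bigoplus_{r\neq 1}S^r$. Thus $d_*-2$ is an equivariant quasi-isomorphism of $J$, and is invertible on $H_{n-1}(\Lambda;J)$. On the other hand $d_*\partial=2\partial$ by naturality. Hence $\partial=0$.
\end{proof}

By the Pontryagin -- Thom construction and Serre's finiteness theorem, the rational homology of any space is spanned by images of closed stably parallelisable manifolds. We deduce:

\begin{cor} \label{S:cor}
There are a closed connected oriented stably parallelisable $n$-manifold $S$ and a map $\varphi\colon S\to E$ with $w(\varphi_*[S])\neq 0$.
\end{cor}

\subsection{Closed arithmetic hyperbolic manifolds} \label{arithmetic}
Let $F$ be a totally real number field with ring of integers $\calO$. Let $q$ be a diagonal quadratic form with coefficients in $\calO$, in a basis $e_0,\ldots,e_n$, with $q(e_0)<0<q(e_1),\ldots,q(e_n)$, whose other Galois conjugates are positive definite. We realise $\matH^n$ as a sheet of $q=-1$. A manifold $M=\matH^n/\Gamma$ is \emph{arithmetic of simplest type} if, up to conjugacy, $\Gamma$ is commensurable with the group of integral isometries of such a form. When $M$ is closed, $q$ is anisotropic over $F$.

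\begin{thm}[Bergeron -- Haglund -- Wise \cite{BHW}] \label{BHW:thm}
If $\matH^n/\Gamma$ is closed and arithmetic of simplest type, a finite-index subgroup of $\Gamma$ virtually retracts onto each of its quasiconvex subgroups. In particular, the quasiconvex subgroups of $\Gamma$ are separable.
\end{thm}

We also need a cover that resembles the cubical torus. Such manifolds underlie the strict hyperbolisation of Charney and Davis \cite{CD}, and wide ones were used by Ontaneda \cite{O}. The argument for the signs below is that of Millson and Raghunathan \cite{MiR}.

\begin{lemma} \label{walls:lemma}
Let $M$ be closed and arithmetic of simplest type, and let $R>1$. Some oriented finite cover $M'$ contains closed embedded cooriented totally geodesic hypersurfaces $V_1,\ldots,V_n$ such that:
\begin{enumerate}
\item distinct lifts to $\matH^n$ of the same $V_i$ are at distance greater than $R$;
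\item lifts of $V_i$ and $V_j$, with $i\neq j$, are orthogonal or at distance greater than $R$;
\item the algebraic intersection number of $V_1,\ldots,V_n$ is not zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma(m)$ be the principal congruence subgroup of $\SO(q,\calO)$ of level $m$. Set $M'=\matH^n/(\Gamma\cap\Gamma(m))$, and let $V_i$ be the image of $e_i^\perp$. The lifts of $V_i$ are hyperplanes $u^\perp$ with $q(u)=q(e_i)$ and $u\equiv e_i$ modulo $m$.

Suppose that lifts $u^\perp$ of $V_i$ and $v^\perp$ of $V_j$ are at distance at most $R$. Then $\langle u,v\rangle-\langle e_i,e_j\rangle$ lies in $m\calO$. It is bounded in terms of $R$ and $q$, and so are its other Galois conjugates, by the Cauchy -- Schwarz inequality. For large $m$ it vanishes. If $i\neq j$ the lifts are orthogonal. If $i=j$ then $q(u-v)=0$, so $u=v$. This proves (1) and (2), and shows that $V_i$ is closed, embedded and cooriented.

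The spinor norm takes finitely many values in $F^*/(F^*)^2$ on the finitely generated group $\SO(q,\calO)$. Each non-trivial value remains non-trivial at some finite place, and the kernel of the local spinor norm is open. So some $\Gamma(m_0)$ has trivial spinor norm, and thus lies in the identity component of $\SO(q,\matR)$.

Now let lifts $u_1^\perp,\ldots,u_n^\perp$ of $V_1,\ldots,V_n$ meet at a point. There is a unique $g\in\SO(q,F)$ with $ge_i=u_i$ for $i\geq1$. The vector $ge_0$ is a fixed multiple of the cross product of the $u_i$, hence a fixed polynomial in them with coefficients in $F$. If $m$ is sufficiently divisible, we get $g\in\Gamma(m_0)$. So $g$ preserves $\matH^n$ and its orientation, and all the points of the non-empty set $V_1\cap\cdots\cap V_n$ have the same sign.
\end{proof}

We call the lifts of the $V_i$ \emph{walls}. Let $t_i\colon M'\to\matR/\matZ$ be the signed distance from $V_i$ on its $\frac12$-neighbourhood, and $\frac12$ elsewhere. By (3), the map
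$$t=(t_1,\ldots,t_n)\colon M'\longrightarrow\matR^n/\matZ^n$$
has non-zero degree.

\subsection{A convex cocompact piece} \label{piece}
Take $\varphi\colon S\to E$ from Corollary \ref{S:cor}. After a homotopy, $\varphi$ is constant on an open ball. Let $A$ be the complement of this ball and $U$ the complement of its centre. The open manifold $U$ is parallelisable, so there is an orientation-preserving immersion $\iota\colon U\to\matR^n$ by Hirsch's theorem \cite{H}. We rescale $\iota$ so that every $a\in A$ has a neighbourhood mapped diffeomorphically onto the ball of radius $4\sqrt n$ about $\iota(a)$.

A \emph{cube} of $U$ is a subset that $\iota$ maps homeomorphically onto a unit cube of the integer grid. The union $W$ of the finitely many cubes that meet $A$ contains $A$ in its interior. Form the fibre product
$$\hat U=\{(u,z)\in U\times M' : \iota(u)=t(z) \bmod \matZ^n\}.$$
The projection $\hat U\to M'$ is a local homeomorphism, which orients $\hat U$. The projection $\hat t\colon\hat U\to U$ is proper and has the same degree as $t$.

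Let $X$ be a component of the compact set $\hat t^{-1}(W)$. The map $X\to M'$ lifts to a locally injective equivariant map $\dev\colon\tilde X\to\matH^n$ of universal covers. We give $\tilde X$ the induced path metric.

\begin{prop} \label{piece:prop}
If $R$ is large enough in terms of $n$, then $\dev$ is injective and is a quasi-isometric embedding.
\end{prop}

\begin{proof}
Fix $\rho>1$ and take $R=2(2n+1)^{n+1}\rho$. We claim that $\dev$ is $(2n+1)$-bi-Lipschitz on the open ball of radius $\rho$ about any $x\in\tilde X$. We will use that the nearest-point projection to a hyperplane preserves every hyperplane orthogonal to it, as well as its two sides, and does not increase distances.

Put $z=\dev(x)$. At most $n$ walls meet $B(z,R/2)$, and they are pairwise orthogonal. So for some $r=(2n+1)^j\rho$, with $0\leq j\leq n$, the balls $B(z,r)$ and $B(z,(2n+1)r)$ meet the same walls. Projecting $z$ to each of these in turn, we reach a point $z_0$ lying on all of them, with $d(z,z_0)\leq nr$. The ball $B=B(z_0,(n+1)r)$ contains $B(z,\rho)$, and all the walls that meet it pass through its centre. They divide it into convex \emph{orthants}, which we take to be closed in $B$.

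Let $u\in W$ be the image of $x$, and lift $t$ to $\tilde t\colon B\to\matR^n$ with $\tilde t(z)=\iota(u)$. The coordinate $\tilde t_i$ takes one integer value $m_i$ if a lift of $V_i$ meets $B$, and none otherwise. So $\tilde t(B)$ lies in an open box $Q$ whose $i$-th factor is of the form $(m_i-1,m_i+1)$ or $(m_i,m_i+1)$ respectively. By our choice of scale, $\iota$ has an inverse branch $\beta\colon Q\to U$ with $\beta(\iota(u))=u$. By uniqueness of lifts, $\beta^{-1}(W)$ is the intersection of $Q$ with a union of unit cubes. Therefore
$$B_x=\{z'\in B:\beta(\tilde t(z'))\in W\}$$
is a union of orthants. It is star-shaped about $z_0$, so the map $B_x\to X$ given by $z'\mapsto(\beta(\tilde t(z')),z')$ lifts to a section $B_x\to\tilde X$ of $\dev$ through $x$. Again by uniqueness of lifts, every path in $\tilde X$ that starts at $x$ and develops into $B$ stays in the image of this section.

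Now take $z_1,z_2\in B_x$, lying in orthants $O_1,O_2\subset B_x$. Each wall that has $O_1$ and $O_2$ on opposite sides meets the segment $[z_1,z_2]$. Projecting $z_1$ to each of these walls in turn gives a point $z_3\in O_1\cap O_2$ with $d(z_1,z_3)\leq n\,d(z_1,z_2)$. The path $[z_1,z_3]\cup[z_3,z_2]$ lies in $B_x$ and has length at most $(2n+1)d(z_1,z_2)$. This proves the claim.

The local description also shows that $\tilde X$ is a geodesic space. Its geodesics develop to paths that are $(2n+1)$-bi-Lipschitz on intervals of length $\rho$. By the local-to-global principle \cite[Chapter 3]{CDP}, there are constants $a,b$ depending only on $n$ such that, for all large $\rho$,
$$d(\dev x_1,\dev x_2)\geq d(x_1,x_2)/a-b \qquad\text{for all } x_1,x_2\in\tilde X.$$
If moreover $\rho>ab$, this inequality and the claim show that $\dev$ is injective.
\end{proof}

\subsection{The proof of Theorem \ref{carry:thm}}
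Suppose first that $M$ is arithmetic of simplest type. The set $\hat t^{-1}(W)$ is compact and locally connected, so it has finitely many components. On each component $X$, the map $\varphi\hat t$ is constant outside a compact subset of the interior of $X$, and so it defines a class in $H_n(E;\matQ)$. These classes add up to $\deg(t)\,\varphi_*[S]$. We choose $X$ so that $w$ does not vanish on its class.

By Proposition \ref{piece:prop}, the group $\pi_1(X)$ injects onto a quasiconvex subgroup $H$ of $\pi_1(M')$, and $X$ embeds in $\matH^n/H$. By Theorem \ref{BHW:thm} and Scott's criterion \cite{Sc}, the compact set $X$ embeds in a finite cover $N$ of $M'$. We extend $\varphi\hat t$ from $X$ to $N$ by a constant, and apply Lemma \ref{classify:lemma}.

If $M$ is any closed hyperbolic $3$-manifold, we use instead a theorem of Sun \cite{Su}: every closed oriented $3$-manifold, and in particular $S$, receives a map of degree $2$ from a finite cover of $M$. We compose this map with $\varphi$. \qed

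\medskip

The last step in the arithmetic case, embedding a piece by separability and extending a map over its complement, is also the pattern of Sun's proof.

\section{The size of the fibres} \label{fibres}

In this section $C$ denotes a constant that may change from line to line, but does not depend on $i$ or on the maps under consideration.

\subsection{Cosystolic expanders}
For a simplicial cochain $\alpha$, let $|\alpha|$ be the number of simplices in its support. We need the expansion property behind Theorem \ref{EK:thm}, with a single family of complexes that serves for all primes. It was proved for $\matF_2$ in \cite{EK}, and for arbitrary abelian coefficient groups by Kaufman and Mass \cite{KM}; see also Dikstein and Dinur \cite{DD}.

\begin{thm}[Evra -- Kaufman, Kaufman -- Mass] \label{KM:thm}
For every $d\geq 2$ there are a finite connected $d$-complex $Y$ and a tower of connected finite covers $Y_i\to Y$, with $\nu_i\to\infty$ vertices, having the following property. For every prime $p$ there are $\lambda>0$ and $0<\mu<1$ such that, for all $i$ and $0\leq j\leq d-1$:
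\begin{enumerate}
\item every coboundary $\gamma\in C^{j+1}(Y_i;\matF_p)$ equals $\delta\alpha$ for some $\alpha$ with $|\alpha|\leq\lambda|\gamma|$;
\item every cocycle $\alpha\in C^j(Y_i;\matF_p)$ with $|\alpha|<\mu \nu_i$ is a coboundary (so it is zero if $j=0$).
\end{enumerate}
\end{thm}

One takes the $d$-skeleta of Ramanujan complexes \cite{LSV} of sufficiently large dimension and thickness, along a nested sequence of congruence subgroups. The references use normalised weighted norms. These are uniformly equivalent to $|\cdot|/\nu_i$, because the degrees are bounded.

We now fix the tower of Theorem \ref{main:thm}. Take $Y$ as above with $d=n-1$, and a finite cover $N$ of $M$ that carries it. All covers of $N$ receive the lifted triangulation.

\begin{lemma} \label{tower:lemma}
There are a prime $p$, a tower of connected finite covers $M_i\to N$, and cochain maps $\Theta_i\colon C^*(M_i;\matF_p)\to C^*(Y_i;\matF_p)$ such that
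$$\Theta_i(1)\neq0,\qquad |\Theta_i\alpha|\leq C|\alpha|,\qquad C^{-1}\nu_i\leq\vol(M_i)\leq C\nu_i.$$
\end{lemma}

\begin{proof}
Choose $p$ dividing no denominator of the matrix of $\Theta$. Let $\Lambda_i=\pi_1(Y_i)$ and $N_i=\tilde N/\Lambda_i$. Reducing modulo $p$ and restricting to $\Lambda_i$-invariant cochains, we get cochain maps $\Theta_i\colon C^*(N_i;\matF_p)\to C^*(Y_i;\matF_p)$. They commute with pull-backs, send $1$ to $1$, and satisfy $|\Theta_i\alpha|\leq C|\alpha|$.

The indicator function of a component of $N_i$ is a cocycle, so its image is a constant. By additivity this constant is non-zero for some component, and then also for some component of $N_{i+1}$ above it. This defines the $M_i$. Finally $\vol(M_i)\leq\vol(N_i)\leq C\nu_i$, and $\nu_i=|\Theta_i(1_{M_i})|\leq C\vol(M_i)$.
\end{proof}

\subsection{Overlap}
Let $1\leq k\leq n-1$ and let $B\subset\matR^k$ be a closed cube. Let
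$$\xi\in H^k(M_i\times B,M_i\times\partial B;\matF_p)$$
be the pull-back of the generator of $H^k(B,\partial B;\matF_p)$. A compact set $\calZ\subset M_i\times{\rm int}\,B$ is \emph{essential} if $\xi$ vanishes on every relative cycle disjoint from $\calZ$. Its \emph{slices} are the sets $\calZ_y=\{z\in M_i:(z,y)\in\calZ\}$.

Here is the basic example. If $g\colon M_i\to M_i$ is homotopic to the identity and $f\colon M_i\to{\rm int}\,B$ is continuous, the image of $(g,f)$ is essential. Indeed it supports a cycle homologous to $M_i\times\{{\rm pt}\}$, and $\xi$ is given by the intersection number with this cycle.

The next proof is Gromov's filling argument \cite{G2,DKW}, with all the fillings made in $Y_i$ instead of $M_i$.

\begin{prop} \label{overlap:prop}
There is $\varepsilon>0$, independent of $i$, such that every essential set has a slice that meets more than $\varepsilon \nu_i$ closed simplices of $M_i$ of dimension at most $k$.
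\end{prop}

\begin{proof}
Suppose that no slice of the essential set $\calZ$ does. A closed simplex that misses $\calZ_y$ also misses all nearby slices. So we can triangulate $B$ so finely that, for each simplex $\tau$ of $B$, there are at most $\varepsilon \nu_i$ simplices $\sigma$ of dimension at most $k$ for which $\sigma\times\tau$ meets $\calZ$.

The closed cells $\sigma\times\tau$ that miss $\calZ$ form a subcomplex $L\supset M_i\times\partial B$. As $\calZ$ is essential and $\matF_p$ is a field, $\xi$ restricts to zero on $(L,M_i\times\partial B)$. It is therefore represented by a cellular cocycle $u$ that vanishes on $L$. For a $j$-simplex $\tau$ of $B$, define $u_\tau\in C^{k-j}(M_i;\matF_p)$ by $u_\tau(\sigma)=u(\sigma\times\tau)$, and set
$$\Psi(\tau)=\pm\Theta_i(u_\tau)\in C^{k-j}(Y_i;\matF_p).$$
With suitable signs, $\delta u=0$ gives $\delta\Psi(\tau)=\Psi(\partial\tau)$ for $j\geq1$. We have $|\Psi(\tau)|\leq C\varepsilon \nu_i$, and $\Psi(\tau)=0$ for $\tau\subset\partial B$. On the fundamental chain of $B$ we have $\Psi([B])=\pm\Theta_i(1)\neq0$.

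By induction on $j=\dim\tau\leq k-1$ we construct $h(\tau)\in C^{k-j-1}(Y_i;\matF_p)$, zero for $\tau\subset\partial B$, such that
$$\delta h(\tau)=\Psi(\tau)-h(\partial\tau),\qquad |h(\tau)|\leq C\varepsilon \nu_i.$$
A vertex $\tau$ is joined to $\partial B$ by an edge path, so $\Psi(\tau)$ is a coboundary, and Theorem \ref{KM:thm}(1) provides $h(\tau)$. For $j\geq1$, the cochain $\Psi(\tau)-h(\partial\tau)$ is a cocycle of degree $k-j\leq n-2$, with support of size at most $C\varepsilon \nu_i$. The constant $C$ does not depend on $\varepsilon$ and increases only $k$ times, so we may assume that $C\varepsilon<\mu$ throughout. Then the cocycle is a coboundary by Theorem \ref{KM:thm}(2), and Theorem \ref{KM:thm}(1) provides $h(\tau)$.

For $j=k$ the same reasoning shows that the $0$-cocycle $\Psi(\tau)-h(\partial\tau)$ is zero. Summing over the $k$-simplices we get $\Psi([B])=h(\partial[B])=0$, a contradiction.
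\end{proof}

\subsection{Random simplices}
A set of small measure may meet many simplices. To deal with this we let the triangulation move with the fibre.

For each vertex $v$ of $M_i$ let $\Omega_v$ be the closed unit ball in $T_vM_i$, with normalised Lebesgue measure, and let $\Omega=\prod_v\Omega_v$. A point $x\in\Omega$ determines a map $g_x\colon M_i\to M_i$ as follows. In the universal cover we send each vertex $v$ to $\exp_v(x_v)$, extend over the simplices linearly in $\matR^{n+1}$, and project radially to the hyperboloid. The map $g_x$ depends continuously on $x$. The set $\sigma_x=g_x(\sigma)$ is the projection of a possibly degenerate geodesic simplex, and depends only on the $x_v$ with $v\in\sigma$. For a compact set $Z\subset M_i$ we put
$$s_j(Z)=\sum_{\dim\sigma\leq j}\Prob\big(\sigma_x\cap Z\neq\emptyset\big).$$

\begin{lemma} \label{crofton:lemma}
For $0\leq j\leq n-1$ we have $s_j(Z)\leq C\,\calH^{n-j}(Z)$.
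\end{lemma}

\begin{proof}
Lift a simplex $\sigma$ of dimension at most $j$ to $\matH^n$. All the corresponding lifts of the $\sigma_x$ lie in a ball $B_\sigma$ of fixed radius about a vertex of $\sigma$. In the Klein model centred there, the hyperbolic and Euclidean metrics on $B_\sigma$ are uniformly equivalent, and $\sigma_x$ is a Euclidean simplex whose vertices have bounded joint density.

Fix the differences between the vertices. The positions of the first vertex for which $\sigma_x$ meets a given set of diameter $r\leq1$ lie in the $r$-neighbourhood of a bounded simplex of dimension at most $j$, which has measure at most $Cr^{n-j}$. Integrating over the differences, we see that $\sigma_x$ meets the set with probability at most $Cr^{n-j}$. By the definition of Hausdorff measure,
$$\Prob(\sigma_x\cap Z\neq\emptyset)\leq C\,\calH^{n-j}(\tilde Z\cap B_\sigma),$$
where $\tilde Z$ is the preimage of $Z$. We sum over $\sigma$, noting that the projection $\bigsqcup_\sigma B_\sigma\to M_i$ has uniformly bounded multiplicity.
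\end{proof}

\begin{prop} \label{moving:prop}
Let $g\colon M_i\to M_i$ be homotopic to the identity, let $f\colon M_i\to\matR^k$ be continuous with $1\leq k\leq n-1$, and put $Z_y=g(f^{-1}(y))$. If $a\geq1$ and $s_k(Z_y)<a$ for all $y$, then $\vol(M_i)\leq Ca$.
\end{prop}

\begin{proof}
Choose a cube $B$ containing $f(M_i)$ in its interior. It suffices to find a continuous map $x\colon B\to\Omega$ such that
\begin{equation} \label{few:eq}
\#\{\sigma:\dim\sigma\leq k,\ \sigma_{x(y)}\cap Z_y\neq\emptyset\}\leq Ca\qquad\text{for all }y\in B.
\end{equation}
Indeed, the self-map $(z,y)\mapsto(g_{x(y)}(z),y)$ of $M_i\times B$ preserves $\xi$, so the preimage $\calZ$ of the essential set $(g,f)(M_i)$ is essential. The slice $\calZ_y$ meets $\sigma$ precisely when $\sigma_{x(y)}$ meets $Z_y$. Proposition \ref{overlap:prop} then gives $\varepsilon \nu_i\leq Ca$.

For $x^0,\ldots,x^k\in\Omega$, consider all the simplices obtained from some $\sigma$ of dimension at most $k$ by giving each vertex $v$ one of the positions $x^0_v,\ldots,x^k_v$. Let $e_k(y;x^0,\ldots,x^k)$ be the number of those that meet $Z_y$, counted with multiplicity. For $-1\leq j<k$, let $e_j(y;x^0,\ldots,x^j)$ be its average over $x^{j+1},\ldots,x^k$. The function $e_k$ is bounded and upper semicontinuous in $y$, and by Fatou's lemma so are all the $e_j$. We have $e_{-1}(y)<C_{-1}a$ with $C_{-1}=(k+1)^{k+1}$.

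Set $C_j=2^{kj}C_{j-1}$. We construct in turn grids $\calG_0,\ldots,\calG_k$ of closed axis-parallel cubes in $\matR^k$, and a point $x(Q)\in\Omega$ for each cube $Q$ meeting $B$, such that
\begin{equation} \label{chain:eq}
e_j\big(y;x(Q_0),\ldots,x(Q_j)\big)<C_ja\qquad\text{whenever } Q_l\in\calG_l,\ y\in B\cap Q_0\cap\cdots\cap Q_j.
\end{equation}
Suppose that this has been done up to $j-1$. A point $y\in B$ lies in all the cubes of at most $2^{kj}$ sequences $Q_0,\ldots,Q_{j-1}$. The sum of $e_j(y;x(Q_0),\ldots,x(Q_{j-1}),x)$ over these sequences has average less than $C_ja$ as $x$ ranges over $\Omega$, so it is less than $C_ja$ for some $x$. By semicontinuity the same $x$ works on a neighbourhood of $y$, which we take so small that it meets no further cubes of the earlier grids. We choose $\calG_j$ so fine that each $Q\cap B$ lies in one of these neighbourhoods, and let $x(Q)$ be the corresponding point. We also arrange that $\calG_j$ shares no hyperplane with the earlier grids.

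A point of $\matR^k$ has only $k$ coordinates, so it lies in the interior of a cube of at least one of the $k+1$ grids. Take a partition of unity $\psi_0,\ldots,\psi_k$ on $B$, with $\psi_j$ supported in the union of the open cubes of $\calG_j$. Number the vertices of $M_i$ as $v_1,\ldots,v_m$. For $y\in B$, divide $[0,m]$ into consecutive intervals $I_0(y),\ldots,I_k(y)$ of lengths $m\psi_j(y)$, pick cubes $Q_j\in\calG_j$ containing $y$, and set
$$x(y)_{v_l}=\sum_{j=0}^k {\rm length}\big(I_j(y)\cap[l-1,l]\big)\cdot x(Q_j)_{v_l}\in\Omega_{v_l}.$$
This is continuous in $y$, because $Q_j$ is unique and locally constant on the support of $\psi_j$. For all but at most $k$ vertices $v$, the vector $x(y)_v$ is one of the $x(Q_j)_v$. Boundedly many simplices contain an exceptional vertex, and by \eqref{chain:eq} fewer than $C_ka$ of the other $\sigma_{x(y)}$ meet $Z_y$. This proves \eqref{few:eq}.
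\end{proof}

\subsection{The proof of Theorem \ref{main:thm}}
We discard finitely many terms of the tower. Proposition \ref{moving:prop} then provides $c'>0$ such that, for all $g$ and $f$ as in its statement,
\begin{equation} \label{big:eq}
s_k(Z_y)\geq c'\vol(M_i)\qquad\text{for some } y.
\end{equation}
Taking $g$ to be the identity and applying Lemma \ref{crofton:lemma} proves (1).

For (2), let $T$ be any triangulation of $M_i$, and let $g$ be the map that fixes its vertices and straightens its simplices. It is homotopic to the identity. Let $P$ be the image under $g$ of an $n$-simplex of $T$. We claim that $s_k(P)\leq C$.

Suppose that $\sigma_x$ meets $P$, with $\dim\sigma\leq k$. Choose intersecting lifts, and view them in the Klein model as affine images of two standard simplices. The pairs of points with the same image form a polytope, cut out by $n$ affine equations in the product of the simplices. A vertex of this polytope lies in a product of faces of total dimension at most $n$. So, for some $j\leq k$, a $j$-face of $\sigma_x$ meets the union $P^{n-j}$ of the $(n-j)$-faces of $P$. Each simplex of the lifted triangulation is a face of boundedly many others. Hence, by Lemma \ref{crofton:lemma},
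$$s_k(P)\leq C\sum_{j=0}^k s_j(P^{n-j})\leq C\sum_{j=0}^k\calH^{n-j}(P^{n-j}).$$
Here $n-j\geq2$, and a hyperbolic simplex of dimension at least $2$ has volume at most $\pi$ \cite[Chapter 6]{T}. This proves the claim.

If $f^{-1}(y)$ meets $b$ of the $n$-simplices of $T$, then $Z_y$ is covered by $b$ such sets $P$, and so $s_k(Z_y)\leq Cb$. Now (2) follows from \eqref{big:eq}. \qed

\subsection{The proof of Corollary \ref{main:cor}}
For (1), apply Proposition \ref{overlap:prop} with $k=n-1$ to the graph of a map on the $(n-1)$-skeleton, extended continuously to $M_i$. Each simplex that it counts lies in an $(n-1)$-simplex, which has fewer than $2^n$ faces, and $M_i$ has at most $C\nu_i$ simplices in all.

For (2), suppose that one term of the tower has been chosen. By residual finiteness it has a finite cover with injectivity radius as large as we like. We apply Theorem \ref{main:thm} to that cover, obtaining a constant $c$, and take as the next term one of the resulting manifolds whose volume $v$ satisfies $\omega(v)\geq 1/c$. \qed

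\section{Final remarks and questions} \label{final}

The bound $\dim Y\leq n-1$ in Theorem \ref{carry:thm} cannot be raised. If $N$ carries an aspherical complex $Y$, the transpose of $\Theta$ splits the map $H_*(N;\matQ)\to H_*(Y;\matQ)$. So no connected $n$-manifold carries a wedge of two $n$-tori.

Our towers are pulled back along a homomorphism to a lattice acting on a building. We have no control on their injectivity radii, and in Corollary \ref{main:cor}(2) large injectivity radius costs an arbitrarily slowly growing factor. This leaves the following open.

\medskip

\noindent{\bf Question 1:}~{\em For which $2\leq k\leq n-1$ is there a tower of closed hyperbolic $n$-manifolds with linear waist in codimension $k$ and with injectivity radius tending to infinity? Can it consist of congruence covers?}

\medskip

Theorem \ref{main:thm}(2) suggests that the large fibres should also have complicated topology, as happens for maps from expanding hyperbolic $3$-manifolds to the line \cite{G1}.

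\medskip

\noindent{\bf Question 2:}~{\em For $k\leq n-2$, does every generic smooth map $M_i\to\matR^k$ have a fibre whose total Betti number is at least a fixed multiple of $\vol(M_i)$?}

\end{document}
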